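\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,times,enumitem,hyperref}
\setlist{noitemsep,topsep=4pt}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\bare}{\mathrm{b}}
\newcommand{\cut}{\mathsf{r}}
\newcommand{\bc}{\mathbf{c}}
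\newcommand{\one}{\mathbf{1}}
\newcommand{\rat}[2]{\langle #1:#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{A Conformal Master Field in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the critical three-dimensional matrix Yukawa model in the planar limit and determine its large-scale behaviour. The Yukawa coupling is arbitrary, and the ratio $\alpha$ of colours to flavours is small but fixed. We show that the sum of all planar graphs converges uniformly in both cut-offs and gives the moments of a field of bounded operators in a tracial von Neumann algebra. This master field has an interacting, M\"obius invariant scaling limit. Both the boson and the fermion acquire non-zero anomalous dimensions, which are analytic functions of $\alpha$.

The field is built without a dynamic or an approximating measure. We obtain its positivity from a criterion on planar kernels acting on the full Fock space, which may be useful for other models.
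\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Super-renormalisable Euclidean quantum field theories are by now well understood at small scales. There they are perturbations of a Gaussian field, and regularity structures \cite{Hai14} and paracontrolled calculus \cite{GIP15} turn this into a systematic solution theory for their Langevin equations. Chandra, Hairer and Peev \cite{CHP25} extended the former to operator-valued noises. They had two applications in mind: models with fermions, of which the Yukawa interaction is the basic example, and the \emph{master fields} that describe matrix field theories in the large $N$ limit.

Much less is known at large scales. When the mass is tuned to its critical value, the effective coupling of such a model grows with the scale. One expects the model to converge to a second fixed point of the renormalisation group, which is interacting and conformally invariant, and whose fields have anomalous dimensions. For local models in three dimensions, this fixed point is not close to the Gaussian one. Rigorous constructions in this dimension have therefore concentrated on long-range or hierarchical models, in which the two fixed points can be brought together.

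In this article we construct both the critical theory and its large-scale limit for a local three-dimensional model, namely the matrix Yukawa model in the planar limit. One contribution is a solution theory for its Dyson equations that is uniform over all scales. A second is the identification of the scaling limit with a solution of the conformal bootstrap equations of Polyakov and Migdal, whose series we show to converge. A third is a proof that the resulting correlation functions are the moments of self-adjoint operators.

\subsection{The Planar Yukawa$_3$ Model}\label{sec:model}

Let $\sigma$ be a field of Hermitian $M\times M$ matrices on $\R^3$ and let $\psi_1,\dots,\psi_N$ be $\CC^M$-valued four-component Dirac fields. We consider the action
\begin{equation}\label{eq:action}
\int_{\R^3}\Big(\sum_{a=1}^N\bar\psi_a\big(z_\bare\slashed\nabla+g_\bare\sigma\big)\psi_a+2N\Tr\big(|\nabla\sigma|^2+r_\bare\sigma^2\big)\Big)\,dx\;,
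\qquad \alpha=\frac{M}{4N}\;.
\end{equation}
To regularise it, fix a function $\cut\colon[0,\infty)\to[0,\infty]$ that vanishes on $[0,1]$, is infinite on $[2,\infty)$, and is such that $1/(1+\cut)$ is smooth. Given cut-offs $0<k\le1\le K<\infty$, we replace the fermionic covariance by
\begin{equation}\label{eq:Sbare}
S_\bare(p)=\Big(i\slashed p\,\big(z_\bare+z_-\cut(k/|p|)+z_+\cut(|p|/K)\big)\Big)^{-1}\;.
\end{equation}
The constants $z_\pm$ only affect the profile of the cut-offs.

Set $\varphi=\sigma/\sqrt\alpha$, integrate out the fermions, and expand
$M^{-1}\mathbb E\Tr\varphi(f_1)\cdots\varphi(f_n)$
in powers of $1/N$ around $\sigma=0$. A graph of genus $h$ comes with a factor $\alpha^\ell M^{-2h}$, so only planar graphs survive when $M,N\to\infty$ with $\alpha$ fixed \cite{tH74,Ven76}. Their sum is a formal power series in $\alpha$, which we denote by $W_n(f_1,\dots,f_n)$. The planar fermion and boson propagators $S(p)$ and $D(p)$ are defined in the same way. We call these the \emph{planar series} of the model and describe them precisely in Section~\ref{sec:graphs}.

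\begin{definition}
A \emph{master field} is a linear map $\varphi$ from real Schwartz functions on $\R^3$ to the self-adjoint elements of a von Neumann algebra $\CM$ with a faithful normal tracial state $\tau$, such that
\[
\|\varphi(f)\|\le C\|f\|\;,\qquad \|f\|:=\sup_p\,(1+|p|)^2|\hat f(p)|\;.
\]
Its moments are the numbers $\tau(\varphi(f_1)\cdots\varphi(f_n))$.
\end{definition}

The Gaussian objects of this theory are the semicircular fields, that is, the $q$-Gaussian fields with $q=0$. They are characterised by the vanishing of all free cumulants of order at least three.

\subsection{Main Results}

\subsubsection{The Critical Master Field}

\begin{theorem}\label{thm:critical}
There exist $\alpha_0,C>0$ with the following property. For all cut-offs there are parameters $z_\bare,g_\bare,r_\bare,z_\pm$, holomorphic in $|\alpha|<\alpha_0$ and real for real $\alpha$, such that:
\begin{enumerate}
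\item The planar series $S$, $D$ and $W_n$ converge for $|\alpha|<\alpha_0$, and
$|W_n(f_1,\dots,f_n)|\le C^n\prod_i\|f_i\|$.
\item As $k\to0$ and $K\to\infty$, they converge to limits that do not depend on $\cut$. The parameters $z_\bare$ and $g_\bare$ converge to limits of the form $1+O(\alpha)$, and the limiting propagators satisfy $S(p)\sim(iz_\bare\slashed p)^{-1}$ and $D(p)\sim|p|^{-2}$ as $|p|\to\infty$.
\item For $\alpha\in(0,\alpha_0)$, the limits of the $W_n$ are the moments of a master field $\varphi$.
\end{enumerate}
\end{theorem}

\subsubsection{The Infrared Fixed Point}

Our second result shows that the mass in Theorem~\ref{thm:critical} is critical and describes the large-scale limit. We write $f^\lambda(x)=\lambda^3f(\lambda x)$.

\begin{theorem}\label{thm:IR}
For $\alpha_0$ small enough, there are holomorphic functions
\begin{equation}\label{eq:exponents}
\eta(\alpha)=\frac{8\alpha}{3\pi^2}+O(\alpha^2)\;,\qquad
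\Delta(\alpha)=1-\frac{8\alpha}{3\pi^2}+O(\alpha^2)
\end{equation}
on $|\alpha|<\alpha_0$ such that the following holds for the limiting theory when $\alpha\in(0,\alpha_0)$.
\begin{enumerate}
\item There are $c_S,c_D>0$ such that $S(p)\sim c_S|p|^{\eta}(i\slashed p)^{-1}$ and $D(p)\sim c_D|p|^{2\Delta-3}$ as $p\to0$.
\item As $\lambda\to0$, the moments of $f\mapsto\lambda^{-\Delta}\varphi(f^\lambda)$ converge to those of a master field $\varphi_\star$.
\item The field $\varphi_\star$ is M\"obius invariant with dimension $\Delta$. That is, if $\mathfrak m$ is a M\"obius transformation and the $f_i$ have compact supports that avoid $\mathfrak m(\infty)$, then the moments are unchanged when each $f_i$ is replaced by $|\det D\mathfrak m|^{1-\Delta/3}f_i\circ\mathfrak m$.
\item The fourth free cumulant of $\varphi_\star$ does not vanish, so $\varphi_\star$ is not semicircular.
\end{enumerate}
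\end{theorem}

\begin{remark}
The Yukawa coupling has a dimension. Rescaling space and the fields brings $z_\bare$ and $g_\bare$ to any prescribed positive values, so the theorems cover every Yukawa coupling. The dimension of the boson changes from $\frac12$ at small scales to nearly $1$ at large scales, and that of the fermion from $1$ to $1+\eta/2$. At $\alpha=0$ the planar series reduce to a geometric series, while for $\alpha>0$ graphs of every order contribute.
\end{remark}

\begin{remark}
We point out what is not proved. The planar limit is taken graph by graph, as in \cite{tH83,Riv84}, and we do not show that the functional integrals at finite $M$ and $N$ converge. We prove positivity of the state $\tau$, but not reflection positivity. Finally, \eqref{eq:action} has no quartic term, since none is needed for renormalisation in three dimensions, and we do not treat one.
\end{remark}

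\subsection{Past Work and Related Literature}

The description of master fields through free probability goes back to \cite{GG95,Dou95}. For finitely many matrices with a convex potential, the planar series was identified with the large $N$ limit in \cite{GMS06}, and the limit was realised through a free diffusion in \cite{GS09}. The work \cite{CHP25} constructs local in time solutions of subcritical equations with free noise, including $\Phi^4_3$, and of the Higgs--Yukawa$_2$ Langevin equation. A scaling-critical equation with many components has recently been solved locally in time \cite{Phi44}. These results on singular equations concern small scales or weakly coupled massive theories.

Planar field theories have long been accessible to constructive methods, because the number of planar graphs grows only exponentially. Asymptotically free planar models in four dimensions were constructed by 't~Hooft \cite{tH82,tH83} and Rivasseau \cite{Riv84}. Felder \cite{Fel85} constructed a planar model with a non-trivial ultraviolet fixed point, using a non-local propagator.

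Non-Gaussian fixed points close to the Gaussian one have been constructed for long-range models with bosons \cite{BMS03,Abd07,Sla18} and with fermions \cite{GK85,GMR21}. In those models the elementary field keeps its Gaussian dimension. Anomalous dimensions of composite fields were obtained in \cite{ACG13,GMRS24}. Local models with anomalous dimensions are known in two dimensions, see for instance \cite{BFM07}.

The fixed point studied here is a matrix version of that of the Gross--Neveu--Yukawa model, for which we refer to \cite{ZJ91,GNY22} and, for planar variants, to \cite{PS23}. The first coefficient of $\eta$ in \eqref{eq:exponents} is the familiar one of the $1/N$ expansion. The closest rigorous work is \cite{CFMS91}, which announces a construction of the ultraviolet limit of the three-dimensional Gross--Neveu model with a large finite number of flavours. We are not aware of an earlier proof, even in the planar limit, that a local three-dimensional model converges at large scales to an interacting conformal theory with anomalous dimensions.

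Several of our tools are classical. Skeleton expansions are due to Dyson \cite{Dys49}, and differentiating a self-energy in order to remove overlapping divergences is due to Ward \cite{War51}. 't~Hooft combined related ideas with planarity. Lemma~\ref{lem:power} follows the method of \cite{FMRS85}. Solving skeleton equations by a conformal ansatz was proposed in \cite{Pol70,Mig71} and developed in \cite{MS72,MT73}, where the individual graphs are shown to be finite. The fact that small perturbations of the free cumulants of a semicircular variable remain positive was found in \cite{BV95}; Section~\ref{sec:pos} proves a statement of this kind for a field.

\subsection{Outline of the Paper}

Section~\ref{sec:graphs} defines the planar series and derives closed equations for the two propagators and the vertex function. Section~\ref{sec:est} bounds the graphs in these equations by an exponential of their size. In Section~\ref{sec:fp} we solve the equations by a contraction argument, in coordinates that record only how the unknowns change from one dyadic scale to the next. Section~\ref{sec:IR} shows that the scale invariant solution is conformal and that it attracts the critical solution. Section~\ref{sec:pos} proves positivity and completes the proofs of the main theorems.

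\subsection{Notations and Conventions}

Let $\gamma_1,\gamma_2,\gamma_3$ be three of the four Hermitian $4\times4$ Dirac matrices, $\slashed p=\sum_ip_i\gamma_i$, and $\tr$ the normalised trace. The $\gamma_i$ generate a Clifford algebra on which $O(3)$ acts by trace-preserving automorphisms, and its odd elements are traceless. An even element fixed by the stabiliser of a non-zero vector is a scalar.

For $P=(p,p')\in\R^6$ we set $|P|=|p|\vee|p'|$, and we fix $P_\star=(e_1,e_1)$. For $s,t>0$ we write $\rat st=(s/t)\vee(t/s)$. Throughout,
\[
\theta=\tfrac1{12}\;,\qquad\delta=\tfrac1{48}\;.
\]
For a function $F$ on $\R^d\setminus\{0\}$ or on $(0,\infty)$, the notation $F=O_\theta(m(t))$ means that
\[
|F(P)|\le Cm(|P|)\;,\qquad|F(P)-F(P')|\le Cm(|P|)\Big(\frac{|P-P'|}{|P|}\Big)^\theta
\quad\text{if }|P-P'|\le\frac{|P|}2\;.
\]
The constants $C,c>0$ change from line to line. Unless indicated by a subscript, they do not depend on graphs, cut-offs, scales or $\alpha$. We decrease $\alpha_0$ finitely many times.

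\section{Planar Graphs and Dyson Equations}\label{sec:graphs}

In this section both cut-offs are present, and all identities are between formal power series in $\alpha$.

\subsection{Graphs and Amplitudes}

\begin{definition}
A \emph{graph} is a planar map in a disc, made of boson lines and oriented fermion lines, in which every component is attached to the boundary by its legs. Each vertex has an incoming fermion line, an outgoing fermion line, and a boson line on their left. Each closed fermion loop has an even number of vertices. We use two kinds of graphs.
\begin{itemize}
\item An \emph{$n$-point graph} has $n$ boson legs and no other legs. Its legs count as lines.
\item A \emph{three-leg graph} is connected, has at least two vertices, and stays connected when any line is removed. Its legs do not count as lines. It has type $\Gamma$ if it has two fermion legs and a boson leg, type $\Sigma$ if it has two fermion legs and a mark, and type $\Pi$ if it has two boson legs and a mark.
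\end{itemize}
A \emph{mark} subdivides a line that borders a distinguished boundary face. For type $\Sigma$ this is the face on the right of the open fermion line, and for type $\Pi$ it is the upper face. We treat the mark as a vertex with a fictitious third leg.
\end{definition}

Let $V$ be the number of vertices other than the mark, let $F$ be the number of fermion loops, and set
\[
\ell(G)=\lfloor V/2\rfloor-F\;.
\]
There are at most $C^{V+n}$ graphs with $V$ vertices and $n$ legs \cite{Tut63}.

Given functions $S$, $D$ on $\R^3$ and $\Gamma$ on $\R^6$, the \emph{amplitude} $A_G$ is defined as follows. Each face carries a momentum in $\R^3$, and each line $e$ carries the difference $p_e$ of the momenta on its right and on its left. A line contributes $S(p_e)$ or $D(p_e)$, and a vertex between $S(p)$ and $S(p')$ contributes $\Gamma(p,p')$. These factors are multiplied along fermion lines, and $-\tr$ is applied to each loop. The momenta of the inner faces are integrated against $(2\pi)^{-3}dy$.

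For type $\Gamma$ the boundary faces carry $0,-p,-p'$, and $A_G$ is a function of $P=(p,p')$. For types $\Sigma$ and $\Pi$ the distinguished face carries $P=p$ and the other one carries $0$. In these two cases, the halves of the marked line together contribute the derivative of their propagator with respect to $p_1$. For an $n$-point graph we multiply by $\prod_i\hat f_i(p_i)$, where $p_i$ is the momentum of the $i$th leg, and integrate over all faces but one.

The planar series $W_n$ is the sum of $\alpha^{\ell(G)}A_G$ over all $n$-point graphs, with the bare rules $S_\bare$, $(|p|^2+r_\bare)^{-1}$ and $g_\bare$. Indeed, a boson line in the expansion of \eqref{eq:action} gives $1/4N$, a fermion loop gives $4N$, and every face not bounded by a fermion loop gives $M$. Euler's formula then yields $\alpha^\ell$. Loops of odd length vanish, since $S_\bare$ is odd. In the same way, let $\Gamma$ be $g_\bare$ plus the sum over graphs of type $\Gamma$, and let $\Sigma$ and $\Pi$ be the sums over unmarked one-line-irreducible graphs with two legs. Then
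\begin{equation}\label{eq:SD}
S=S_\bare+S_\bare\Sigma S\;,\qquad D^{-1}=|p|^2+r_\bare-\Pi\;.
\end{equation}

\begin{remark}\label{rem:bubble}
A loop of length two has weight $\alpha^0$. As always in the $1/N$ expansion, chains of such loops are summed in closed form, which leaves finitely many graphs at each order. This requires $D^{-1}$ to be bounded below by a positive constant at order zero. The coefficients are then real analytic in the constant term of $r_\bare$, and the chains converge absolutely when that term is large. We may therefore ignore the resummation when deriving identities.
\end{remark}

\subsection{Skeleton Graphs}

For a set $U$ of vertices, let $\partial U$ be the number of lines and legs that have exactly one end in $U$.

\begin{definition}
A graph is a \emph{skeleton} if $\partial U\ge4$ for every set $U$ of at least two vertices, apart from the set of all vertices of a three-leg graph. We write $\CG_n$, $\CG_\Gamma$, $\CG_\Sigma$ and $\CG_\Pi$ for the sets of skeletons of each type.
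\end{definition}

The only skeleton with a loop of length two is the marked bubble $G_0\in\CG_\Pi$, for which $\ell=0$. Every other skeleton with $V>0$ has loops of length at least four, so that
\begin{equation}\label{eq:ell}
\ell(G)\ge1\vee V/6\;.
\end{equation}
Every three-leg skeleton other than $G_0$ has a boson line.

\begin{proposition}\label{prop:dyson}
With amplitudes computed from the planar series $S,D,\Gamma$, one has
\[
\Gamma=g_\bare+\sum_{\CG_\Gamma}\alpha^\ell A_G\;,\quad
\partial_1\Sigma=\sum_{\CG_\Sigma}\alpha^\ell A_G\;,\quad
\partial_1\Pi=\sum_{\CG_\Pi}\alpha^\ell A_G\;,\quad
W_n=\sum_{\CG_n}\alpha^\ell A_G\;.
\]
\end{proposition}

\begin{proof}
By the Leibniz rule, $\partial_1\Sigma$ and $\partial_1\Pi$ are the sums over all graphs of types $\Sigma$ and $\Pi$ with the bare rules. It remains to show that every graph comes from a unique skeleton by substitution.

Since loops have even length, no set is joined to the rest of a graph by an odd number of boson lines only. In particular $\partial U\ge2$ for all non-empty $U$. The inequality
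\begin{equation}\label{eq:submod}
\partial(U\cup U')+\partial(U\cap U')\le\partial U+\partial U'
\end{equation}
shows that the maximal sets with $\partial U=2$ are disjoint. They do not contain the mark, and we replace each by a line. In the resulting graph $\partial U\ge3$ for all non-empty $U$.

Now consider the maximal proper subsets with $\partial U=3$. If two of them intersect, then \eqref{eq:submod} gives $\partial(U\cup U')=\partial(U\cap U')=3$. The companion inequality
$\partial(U\setminus U')+\partial(U'\setminus U)\le\partial U+\partial U'$
gives $\partial(U\setminus U')=3$. Since $\partial U\equiv|U|$ modulo $2$, the sets $U$, $U\cap U'$ and $U\setminus U'$ would all be odd, which is impossible. The maximal sets are therefore disjoint, and contracting them gives a skeleton.

Summing over the graphs with a given skeleton produces $S$ or $D$ on each line and $\Gamma$ at each unmarked vertex. By the Leibniz rule again, the mark and its two lines sum to the derivative of $S$ or $D$. The exponent $\ell$ is additive under these substitutions.
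\end{proof}

By $O(3)$-equivariance, $\Pi$ is radial and $\Sigma(p)=i\slashed p\,(z_\bare-z(|p|))$ for a scalar function $z$. Set $\zeta(t)=(tz(t))'$ and $b(t)=-\partial_1\Pi(te_1)$. With $t=|p|$, equation \eqref{eq:SD} becomes
\begin{equation}\label{eq:props}
\begin{aligned}
S(p)^{-1}&=i\slashed p\,\big(z(t)+z_-\cut(k/t)+z_+\cut(t/K)\big)\;,\qquad z(t)=\frac1t\int_0^t\zeta\;,\\
D(p)^{-1}&=\mathsf m+\int_0^tb+\mathsf Zt^2\;,
\end{aligned}
\end{equation}
where $\mathsf m=r_\bare-\Pi(0)$ and $\mathsf Z=1$. Proposition~\ref{prop:dyson} becomes
\begin{equation}\label{eq:dyson}
\zeta=z_\bare+\sum_{\CG_\Sigma}\alpha^\ell\zeta_G\;,\qquad
\Gamma=g_\bare+\sum_{\CG_\Gamma}\alpha^\ell A_G\;,\qquad
b=\sum_{\CG_\Pi}\alpha^\ell b_G\;,
\end{equation}
where, using that $\partial_1\Pi$ is odd,
\[
\zeta_G(t)=i\tr\big(\gamma_1A_G(te_1)\big)\;,\qquad
b_G(t)=\tfrac12\big(A_G(-te_1)-A_G(te_1)\big)\;.
\]

\begin{remark}\label{rem:unique}
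Given $z_\bare,g_\bare,z_\pm$ and $\mathsf m$, equations \eqref{eq:props} and \eqref{eq:dyson} have a unique formal solution. At each order, $\zeta$ and $\Gamma$ are determined by the lower orders, and they determine $S$, then $b$, then $D$.
\end{remark}

\section{Estimates on Skeleton Graphs}\label{sec:est}

From now on the cut-offs may be absent. We expect both propagators to behave like $|p|^{-1}$ and the vertex to be bounded, up to factors that vary like small powers. These factors are unbounded, but they almost cancel at each vertex.

\begin{definition}\label{def:controlled}
Let $\zeta,g\colon(0,\infty)\to\CC\setminus\{0\}$ satisfy $\zeta(1)=g(1)=1$ and
\begin{equation}\label{eq:slow}
|\zeta(t)/\zeta(s)|+|g(t)/g(s)|\le C\rat st^{\delta/8}\;,
\end{equation}
and set $w=g/\zeta$. We say that $(S,D,\Gamma)$ is \emph{controlled} by $(\zeta,g)$ if, for $i\in\{0,1\}$,
\[
\nabla^iS=O_\theta\big(|\zeta(t)|^{-1}t^{-1-i}\big)\;,\quad
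\nabla^iD=O_\theta\big(|w(t)|^{-2}t^{-1-i}\big)\;,\quad
\Gamma=O_\theta(|g(t)|)\;.
\]
\end{definition}

\subsection{Power Counting}

Let $\mu$ and $\bar\mu$ be the smallest and the largest of the $|p_e|$ over the lines of a graph. Let $R_v$ be the ratio of the largest to the smallest $|p_e|$ over the lines at a vertex $v$, and set
\[
\CW_G=\prod_e|p_e|^{-1}\prod_vR_v^\delta\;.
\]
Here the marked line counts as two lines.

\begin{lemma}\label{lem:power}
If $G$ is a three-leg skeleton then, for all $P$ and all $m\in\Z$,
\begin{equation}\label{eq:pc3}
\int_{2^m\le\mu<2^{m+1}}(\bar\mu/\mu)^{1/8}\,\CW_G\le C^V\;.
\end{equation}
If $G\in\CG_n$, then
\begin{equation}\label{eq:pcn}
\int\CW_G\prod_{i=1}^n\frac{\rat{|p_i|}1^\delta}{(1+|p_i|)^2}\le C^{V+n}\;.
\end{equation}
\end{lemma}

\begin{proof}
In the second case, collapse the boundary of the disc to an additional vertex $\infty$. Split the domain according to the integers $j_e$ with $2^{j_e}\le|p_e|<2^{j_e+1}$. For $t\in\Z$, let $G_t$ consist of all vertices and of the lines with $j_e\ge t$. Adding lines greedily in decreasing order of $j_e$ gives a spanning tree that restricts to a spanning forest of every $G_t$. The momenta of the lines outside this tree are coordinates with Jacobian one. Up to a constant per line, the integral of $\prod_e|p_e|^{-1}$ over this region is therefore at most $2^E$, where
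\[
E=3\sum_{e\text{ not in the tree}}j_e-\sum_ej_e=\sum_{t\ge1}\omega_t+\sum_{t\le0}(\omega_t-\omega_{-\infty})\;.
\]
Here $\omega_t$ is three times the number of independent cycles of $G_t$ minus its number of lines.

For a component $H$ of $G_t$, let $\nu(H)$ be the number of half-edges at its vertices, other than $\infty$, that do not belong to $H$. If $\infty\notin H$, then trivalence shows that $H$ contributes $3-\nu(H)$ to $\omega_t$. This is zero if $H$ is a single vertex or an entire three-leg graph. In all other cases $\nu(H)\ge4$, because $G$ is a skeleton, and the contribution is at most $-\nu(H)/4$.

Call a vertex $v\ne\infty$ \emph{split} at $t$ if some but not all of its lines lie in $G_t$. A component $H$ has at most $\nu(H)$ split vertices, and it has none in the two exceptional cases. The number of pairs $(v,t)$ with $v$ split at $t$ is
\[
\Omega=\sum_v\Big(\max_{e\ni v}j_e-\min_{e\ni v}j_e\Big)\;.
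\]
For a three-leg graph, $\omega_{-\infty}=0$, and so $E\le-\Omega/4$. By connectedness $\bar\mu/\mu\le2^{\Omega+1}$, and $\prod_vR_v\le C^V2^\Omega$. The region thus contributes at most $C^V2^{-\Omega/10}$ to \eqref{eq:pc3}.

To sum over the regions, choose a line with $j_e=m$ and explore the graph from it, one vertex at a time. Each vertex reveals at most two new lines, whose scales differ from that of an earlier line by at most the term of $\Omega$ at this vertex. Each new scale can therefore be summed at the cost of a constant, which proves \eqref{eq:pc3}.

For an $n$-point graph, $\omega_{-\infty}=n$. Let $j_i$ be the scale of the $i$th leg and let $a_t$ be the number of $i$ with $j_i\ge t$. The component $H$ of $\infty$ contributes $a_t-\nu(H)$ to $\omega_t$, so $E\le\sum_ij_i-\Omega/4$. The region then contributes at most $C^{V+n}2^{-\Omega/10-\sum_i|j_i|/2}$ to \eqref{eq:pcn}. We sum as before, starting from the legs.
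\end{proof}

\subsection{Bounds on Amplitudes}

By \eqref{eq:pc3}, a three-leg amplitude may diverge at large momenta. We therefore \emph{define} $A_G(P)-A_G(P')$ as the integral of the difference of the two integrands. Let $\CN_G$ be $|g|$, $|\zeta|$ or $|w|^2$ for types $\Gamma$, $\Sigma$ and $\Pi$ respectively.

\begin{proposition}\label{prop:amp}
Let $(S,D,\Gamma)$ be controlled. All of the following bounds hold with the absolute value inside the integral.
\begin{enumerate}
\item If $G$ is a three-leg skeleton and $|P-P'|\le|P|/2$, then
\[
|A_G(P)-A_G(P')|\le C^V\CN_G(|P|)\Big(\frac{|P-P'|}{|P|}\Big)^\theta\;.
\]
For $L\ge1$, the region $\bar\mu\ge L|P|$ obeys the same bound with an additional factor $L^{-\theta/2}$.
\item Suppose that the bounds on $D$ and $\nabla D$ also hold with an additional factor $(\Lambda/t)^\theta$. Then every three-leg skeleton $G\neq G_0$ satisfies
$|A_G(P)|\le C^V\CN_G(|P|)(\Lambda/|P|)^\theta$.
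\item If $G\in\CG_n$, then $|A_G(f_1,\dots,f_n)|\le C^{V+n}\prod_i\|f_i\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give each fermion half-edge the weight $\varrho=|\zeta|^{1/2}$ and each boson half-edge the weight $\varrho=|w|$. A line is bounded by $C\varrho(|p_e|)^{-2}|p_e|^{-1}$. Since $|g|=|\zeta||w|$, a vertex is bounded by the product of the weights of its half-edges. By momentum conservation, we may evaluate these weights at the largest momentum of its lines. The bounds on $\nabla S$ and $\nabla D$ say that a mark behaves in the same way.

By \eqref{eq:slow}, the weights at $v$ cancel those of its lines, up to a factor $CR_v^{3\delta/8}$. In an $n$-point graph, a factor $|w(|p_i|)|^{-1}$ remains for each leg, and the third claim follows from \eqref{eq:pcn}. In a three-leg graph the weights of the legs remain. Evaluating them at $\mu$ costs a factor $C(\bar\mu/\mu)^{\delta/2}\le C\prod_vR_v^{\delta/2}$. The integrand $I$ therefore satisfies
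\begin{equation}\label{eq:majorant}
|I|\le C^V\CN_G(\mu)\CW_G\;.
\end{equation}

Let $\rho=|P-P'|$, and use primes for quantities computed at $P'$. Every line momentum changes by at most $2\rho$. If $\mu\ge4\rho$, we apply the H\"older bounds to one factor at a time. If $\mu<4\rho$, then $\mu'<6\rho$ and we apply \eqref{eq:majorant} to both terms. In either case
\begin{equation}\label{eq:diff}
|I-I'|\le C^V\Big((\rho/\mu)^\theta\CN_G(\mu)\CW_G+(\rho/\mu')^\theta\CN_G(\mu')\CW_G'\Big)\;.
\end{equation}
Momentum conservation gives $|P|\le2\bar\mu$. Treating the cases $\mu\ge|P|$ and $\mu<|P|$ separately, we obtain
\[
\Big(\frac{|P|}\mu\Big)^\theta\Big(\frac{\bar\mu}{|P|}\Big)^{\theta/2}\frac{\CN_G(\mu)}{\CN_G(|P|)}
\le C\Big(\frac{\bar\mu}\mu\Big)^{1/8}\rat\mu{|P|}^{-\delta}\;.
\]
The first claim follows by summing \eqref{eq:pc3} over $m$. For the second, $G$ has a boson line, so \eqref{eq:majorant} holds with an additional factor $(\Lambda/\mu)^\theta$. The same sum applies.
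\end{proof}

\begin{remark}\label{rem:dominated}
The majorants in this proof depend only on the constants in Definition~\ref{def:controlled}. By dominated convergence, the quantities in Proposition~\ref{prop:amp} are therefore continuous under pointwise convergence of $S,D,\Gamma,\nabla S,\nabla D$. They are also holomorphic in any parameter on which these functions depend holomorphically.
\end{remark}

\section{Fixed-Point Map}\label{sec:fp}

We solve \eqref{eq:props} and \eqref{eq:dyson} for a family of parameters that is closed under rescaling,
\[
\bc=(k,\Lambda,K)\;,\qquad 0\le k\le\Lambda\le K\le\infty\;,\quad k<\infty\;,\quad\Lambda>0\;.
\]
Let $g(t)=\Gamma(tP_\star)$, which is a scalar, and let $w=g/\zeta$. We impose the renormalisation conditions
\begin{equation}\label{eq:ren}
\zeta(1)=g(1)=1\;,\quad z_-=\zeta(k)\;,\quad z_+=\zeta(K)\;,\quad
\mathsf m=kw(k)^2\;,\quad\mathsf Z=w(\Lambda)^2/\Lambda\;.
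\end{equation}
The terms of \eqref{eq:props} that involve $k=0$, $K=\infty$ or $\Lambda=\infty$ are dropped. The model \eqref{eq:action} has $\Lambda=1$. Removing its cut-offs leads to $\bc_\circ=(0,1,\infty)$, and its large-scale limit will correspond to $\bc_\star=(0,\infty,\infty)$.

\subsection{Dyadic Coordinates}

\begin{definition}
Let $\CX$ be the complex Banach space of bounded sequences $X=(u_j,v_j,h_j)_{j\in\Z}$ of the following form. The functions $u_j,h_j$ belong to $C^\theta([\frac12,2])$, with $u_j(1)=0$. The function $v_j$ is $C^\theta$ on $\{\frac12\le|P|\le2\}\subset\R^6$, takes values in the even Clifford algebra, is $O(3)$-equivariant, and satisfies $v_j(P_\star)=0$.
\end{definition}

Fix a smooth function $\vartheta\ge0$ supported in $(\frac12,2)$ with $\sum_j\vartheta(2^{-j}t)=1$. Given a small $X\in\CX$, define $\zeta_j$ and $g_j$ for $j\in\Z$ by
\[
\zeta_0=g_0=1\;,\qquad\zeta_{j+1}=\zeta_j(1+u_j(2))\;,\qquad g_{j+1}=g_j(1+v_j(2P_\star))\;,
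\]
and set
\[
\zeta(t)=\sum_j\vartheta(2^{-j}t)\,\zeta_j\big(1+u_j(2^{-j}t)\big)\;,\qquad
\Gamma(P)=\sum_j\vartheta(2^{-j}|P|)\,g_j\big(1+v_j(2^{-j}P)\big)\;.
\]
Equations \eqref{eq:props} and \eqref{eq:ren} then define $S$. The bubble $G_0$ has no boson line, so we can set
\[
b(t)=b_{G_0}(t)+w(t)^2\sum_j\vartheta(2^{-j}t)\,h_j(2^{-j}t)\;.
\]
This in turn defines $D$.

\begin{lemma}\label{lem:controlled}
There is an $\eps>0$ such that, for $\|X\|<\eps$, the triple $(S,D,\Gamma)$ is controlled by $(\zeta,g)$, uniformly in $X$ and $\bc$. The bounds on $D$ and $\nabla D$ also hold with an additional factor $(\Lambda/t)^\theta$. The values of all these functions are holomorphic in $X$.
\end{lemma}

\begin{proof}
We shrink the ball three times. We use repeatedly that a bounded holomorphic function on a ball differs from its value at the origin by $O(\|X\|)$.

On a first ball, \eqref{eq:slow} holds, together with $\zeta=O_\theta(|\zeta|)$ and $\Gamma=O_\theta(|g|)$. It follows that $z(t)/\zeta(t)=1+O(\|X\|)$. The same holds for $z_\pm/\zeta(t)$ wherever the corresponding cut-off term is finite and non-zero. Since $(tz)'=\zeta$, this gives the bounds on $S$ and $\nabla S$ on a second ball.

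On that ball, Proposition~\ref{prop:amp} applied to $G_0$ gives $b=O_\theta(|w|^2)$. Write $D^{-1}=t\,w(t)^2\,Q(t)$. Then
\[
Q(t)=q_-(t)+q_+(t)+\frac{B(t)}t+O(\|X\|)\;,\qquad
q_-=\frac{k\,w(k)^2}{t\,w(t)^2}\;,\quad q_+=\frac{t\,w(\Lambda)^2}{\Lambda\,w(t)^2}\;,
\]
where $B(t)\le Ct$ is the value of $\int_0^tb$ at $X=0$. Explicitly,
\[
B(|p|)=\frac12\int|s(y+p)-s(y)|^2\frac{dy}{(2\pi)^3}\;,\qquad
s(y)=\frac{y\,|y|^{-2}}{1+\cut(k/|y|)+\cut(|y|/K)}\;.
\]
This is immediate when both cut-offs are present, and follows by dominated convergence otherwise.

Without cut-offs, the integrand is $|p|^2|y|^{-2}|y+p|^{-2}$ and $B(t)=t/16$. The infrared cut-off changes $s$ by a function whose squared $L^2$-norm is at most $Ck$. The ultraviolet cut-off changes it by a function whose gradient has squared $L^2$-norm at most $C/K$. Since $\Lambda\le K$, we conclude that
\[
k+B(t)+t^2/\Lambda\ge ct\;,
\]
which says that $Q\ge c$ at $X=0$.

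Fix a large constant $L$. If $t<k/L$, then $|q_-|\ge cL^{1/2}$, while the other terms of $Q$ are bounded. If $t>L\Lambda$, the same holds for $q_+$. In the remaining range $Q$ is bounded, so it is within $C_L\|X\|$ of its value at $X=0$. On a third ball we therefore have
\[
|Q|\ge c\,(1+|q_-|+|q_+|)\;.
\]
Moreover, $\partial_tD^{-1}=b+2\mathsf Zt=O_\theta\big(|w|^2(1+|q_+|)\big)$ and $(1+|q_+|)^{-1}\le C(\Lambda/t)^\theta$. The bounds on $D$ and $\nabla D$ follow.
\end{proof}

\subsection{Solving the Dyson Equations}

Define $\Phi_\bc(X)=(\tilde u_j,\tilde v_j,\tilde h_j)_j$ by
\begin{align*}
\tilde u_j(t)&=\zeta_j^{-1}\sum_{\CG_\Sigma}\alpha^\ell\big(\zeta_G(2^jt)-\zeta_G(2^j)\big)\;,\\
\tilde v_j(P)&=g_j^{-1}\sum_{\CG_\Gamma}\alpha^\ell\big(A_G(2^jP)-A_G(2^jP_\star)\big)\;,\\
\tilde h_j(t)&=w(2^jt)^{-2}\sum_{\CG_\Pi\setminus\{G_0\}}\alpha^\ell\,b_G(2^jt)\;.
\end{align*}
Only differences of amplitudes appear. The function $\tilde v_j$ is equivariant when $K<\infty$, because the amplitudes themselves then converge. Remark~\ref{rem:dominated} extends this to all $\bc$.

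Multiplying $\zeta$ and $\Gamma$ by constants, and $b$ by the corresponding constant $w^2$, leaves $\Phi_\bc$ unchanged. The normalisation at scale $1$ is therefore immaterial.

\begin{proposition}\label{prop:fp}
For $|\alpha|<\alpha_0$ and every $\bc$, the map $\Phi_\bc$ is a contraction of $\{\|X\|\le\eps/2\}$ with Lipschitz constant at most $\frac12$. Its fixed point $X^\bc$ is holomorphic in $\alpha$ and satisfies $\|X^\bc\|\le C|\alpha|$. The series $W_n^\bc=\sum_{\CG_n}\alpha^\ell A_G$ built from it converges and satisfies
\begin{equation}\label{eq:Wbound}
|W_n^\bc(f_1,\dots,f_n)|\le C^n\prod_i\|f_i\|\;.
\end{equation}
The numbers $W_n^\bc(f_1,\dots,f_n)$ are continuous in $\bc$. So are $S$, $D$, $\Gamma$ and $\zeta$, locally uniformly away from the origin.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:amp}, \eqref{eq:ell} and the bound on the number of graphs,
\[
\|\Phi_\bc(X)\|\le\sum_{V\ge2}C^V|\alpha|^{1\vee V/6}\le C|\alpha|\qquad\text{for }\|X\|<\eps\;.
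\]
A bounded map into $\CX$ whose point values are holomorphic is holomorphic. Cauchy's estimate then bounds the derivative of $\Phi_\bc$ by $2C|\alpha|/\eps$ on the ball of radius $\eps/2$. This gives the fixed point, as a uniform limit of holomorphic iterates. The bound \eqref{eq:Wbound} follows from the third part of Proposition~\ref{prop:amp}.

Let $\bc_n\to\bc$. By the Arzel\`a--Ascoli theorem, a subsequence of $X^{\bc_n}$ converges uniformly in each coordinate to some $X$ in the ball. By Remark~\ref{rem:dominated}, applied first to $G_0$ and then to the other graphs, $X=\Phi_\bc(X)$. Hence $X=X^\bc$, and continuity follows.
\end{proof}

At the fixed point, all the terms in the partitions of unity agree. Thus the last equation of \eqref{eq:dyson} holds, and the first two hold for differences of values.

The solution has two symmetries. First, let $\lambda\in2^\Z$. Every line has degree $-1$, so $X^{\bc/\lambda}$ is a shift of the sequence $X^\bc$. With $\zeta$ and $w$ taken at $\bc$, this gives
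\begin{equation}\label{eq:scaling}
\begin{gathered}
S^{\bc/\lambda}(p)=\lambda\zeta(\lambda)S^\bc(\lambda p)\;,\qquad
D^{\bc/\lambda}(p)=\lambda w(\lambda)^2D^\bc(\lambda p)\;,\\
W_n^{\bc/\lambda}(f_1,\dots,f_n)=\big(w(\lambda)/\lambda\big)^nW_n^\bc(f_1^\lambda,\dots,f_n^\lambda)\;.
\end{gathered}
\end{equation}

Second, reflecting a graph and reversing its fermion lines permutes each set of skeletons. Since the adjoint reverses products, for real $\alpha$ the map $\Phi_\bc$ commutes with the involution that conjugates $u_j$ and $h_j$ and sends $v_j(p,p')$ to $v_j(p',p)^\dagger$. By uniqueness, $\zeta$, $g$ and $D$ are then real, and
\begin{equation}\label{eq:mirror}
S(p)^\dagger=-S(p)\;,\qquad\Gamma(p,p')^\dagger=\Gamma(p',p)\;.
\end{equation}
The functions $\zeta$, $g$ and $D$ are in fact positive, since they do not vanish and are positive at $\alpha=0$.

\subsection{Removing the Cut-Offs}

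\begin{proof}[Proof of Theorem~\ref{thm:critical}, parts 1 and 2]
Let $\Lambda=1$, so that $\mathsf Z=1$. By the second part of Proposition~\ref{prop:amp}, the amplitudes of $\CG_\Sigma$ and $\CG_\Gamma$ converge absolutely, and
\[
\sup|u_j|+\sup|v_j|\le C|\alpha|2^{-\theta j}\qquad(j\ge0)\;.
\]
Hence $\zeta$ and $\Gamma$ have limits $z_\bare,g_\bare=1+O(\alpha)$ at infinity, and \eqref{eq:dyson} holds with these constants. They are holomorphic in $\alpha$. They are also continuous in $(k,K)$, since the above bound is uniform.

Now let $k>0$ and $K<\infty$, and take $z_\pm$ and $\mathsf m$ from \eqref{eq:ren}. The coefficient of $\Pi(0)$ at any order involves $r_\bare$ only at lower orders, so there is a unique formal series $r_\bare$ with $r_\bare-\Pi(0)=\mathsf m$. At order zero, $D^{-1}=k+B+|p|^2\ge k$, as Remark~\ref{rem:bubble} requires.

By Cauchy's formula and Remark~\ref{rem:dominated}, Taylor coefficients in $\alpha$ can be taken under the integrals. The Taylor series of our solution is thus a formal solution of \eqref{eq:props} and \eqref{eq:dyson}. By Remark~\ref{rem:unique} it is the planar series. By Proposition~\ref{prop:dyson}, the Taylor series of $W_n^\bc$ is the planar series $W_n$.

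Removing the vertex next to one leg of a graph for $\Pi$ gives the identity
\[
\Pi(0)=-g_\bare\int\tr\big(S(y)\Gamma(y,y)S(y)\big)\frac{dy}{(2\pi)^3}\;.
\]
So $r_\bare$ is holomorphic as well, and it is real for real $\alpha$ by \eqref{eq:mirror}. This proves the first part.

Convergence as $\bc\to\bc_\circ$ is contained in Proposition~\ref{prop:fp}, and the map $\Phi_{\bc_\circ}$ does not involve $\cut$. The behaviour at large $|p|$ follows from \eqref{eq:props}, because $\zeta\to z_\bare$ and $b$ stays bounded at infinity.
\end{proof}

\section{The Infrared Fixed Point}\label{sec:IR}

In this section we identify $X^{\bc_\star}$. We find a fixed point within a finite-dimensional family of conformally covariant functions, and then appeal to uniqueness.

\subsection{Conformal Graphs}

Let $\eta,\kappa$ be small complex numbers, and set
\[
\Delta=1-\eta+\kappa\;,\qquad a=3-\Delta\;,\qquad a'=1+\Delta-\eta\;.
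\]
Write $H_s(x)=|x|^{-s}$ and $\slashed H_s(x)=\slashed x|x|^{-s-1}$. For $s$ near $2$, their Fourier transforms are non-zero multiples of $|p|^{s-3}$ and $\slashed p|p|^{s-4}$. The conformal vertex is the triangle
\[
T(x_1,x_2,x_3)=\slashed H_a(x_1-x_3)\,\slashed H_a(x_3-x_2)\,H_{a'}(x_1-x_2)\;,
\]
with fermion lines attached at $x_1,x_2$ and a boson line at $x_3$. For $\operatorname{Re}\kappa>0$, it corresponds in momentum space to a multiple of
\[
\hat T(p,p')=\int\frac{\slashed p+\slashed y}{|p+y|^{4-a}}\,\frac{\slashed p'+\slashed y}{|p'+y|^{4-a}}\,|y|^{a'-3}\,dy\;,
\]
which is homogeneous of degree $-\kappa$.

Subtracting $\one_{|y|>1}|y|^{-3-\kappa}$ from the integrand gives $\hat T=4\pi/\kappa+R$. For $P\ne0$, at most two of the three singularities of order about $1$ coincide. Hence $R$ is holomorphic in $(\eta,\kappa)$ near the origin, with values in $C^\theta$ on every annulus. It follows that
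\[
\Gamma_{\eta,\kappa}:=\frac{\hat T}{\hat T(P_\star)}=1+\kappa\,\Theta\;,\qquad
\Theta(P)=\frac{R(P)-R(P_\star)}{4\pi+\kappa R(P_\star)}\;,
\]
extends holomorphically to a polydisc around the origin. By homogeneity, $\Theta(2P_\star)=(2^{-\kappa}-1)/\kappa\neq0$.

\begin{lemma}\label{lem:conformal}
Let $S$ and $D$ be multiples of the Fourier transforms of $\slashed H_{2+\eta}$ and $H_{2\Delta}$, and let $\Gamma=\Gamma_{\eta,\kappa}$.
\begin{enumerate}
\item For $G\in\CG_\Gamma$, the function $A_G(\cdot)-A_G(P_\star)$ is a scalar multiple of $\Theta$.
\item For $G\in\CG_n$ and $f_i\in C_c^\infty(\R^3\setminus\{0\})$, the amplitude $A_G(f_1,\dots,f_n)$ is unchanged when each $f_i$ is replaced by $|x|^{2\Delta-6}f_i(x/|x|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triple is controlled by $\zeta=t^{-\eta}$ and $g=t^{-\kappa}$. In the first claim, the multiple is determined by the value at $2P_\star$. Both claims are thus identities between holomorphic functions of $(\eta,\kappa)$, and we may assume that $\eta$ is real and $\kappa>0$. Constants in this proof may depend on $G$ and $\kappa$.

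Replace each vertex of $G$ by the triangle $T$. This gives a Feynman graph in position space, in which each line $e$ carries $H_{s_e}$ or $\slashed H_{s_e}$ with $s_e$ close to $2$. By the choice of $a$ and $a'$, the three exponents at each corner of a triangle add up to $6$. Here we give amputated legs the exponents $2+\eta$ and $2\Delta$.

\emph{Absolute convergence.} By Weinberg's theorem \cite{Wei60,Hai18}, the function $\prod_e|x_{e_+}-x_{e_-}|^{-s_e}$ is locally integrable provided that $\sum_{e\subset U}s_e<3(|U|-1)$ for every set $U$ of at least two points. For a set of corners, this says that the exponents of the lines and legs leaving $U$ add up to more than $6$. That is true if $\partial U\ge4$. It is also true for a single triangle and for an entire graph of type $\Gamma$, where the sum is $6+2\kappa$.

There is no other case. To see this, let $U'$ be the union of the triangles that have at least two corners in $U$. Passing from $U$ to $U'$ lowers $\partial U$ by at least one for each triangle that meets $U$ without being contained in it. If $U'$ is non-empty, the claim follows because $G$ is a skeleton. If $U'$ is empty, then $\partial U\ge2|U|\ge4$.

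In an $n$-point graph, $U$ may also contain $m\ge1$ end points of legs. The sum then has to exceed $6-m(6-2\Delta)$. This number is negative if $m\ge2$, and if $m=1$ then at least two lines leave $U$.

Finally, under stereographic projection the conformal factors at an integrated corner cancel the Jacobian. The integral against Schwartz functions is therefore bounded by the corresponding integral on the three-sphere, which is finite.

\emph{Fourier transform.} In momentum space, the absolute integral for each triangle is at most $C|P|^{-\kappa}$. By \eqref{eq:majorant} and \eqref{eq:pc3}, the absolute integral for $G\in\CG_\Gamma$ is at most
\[
C\sum_m2^{-\kappa m}\big(1\wedge2^m/|P|\big)^{1/8}\le C|P|^{-\kappa}\;.
\]
For $G\in\CG_n$, it is finite by Proposition~\ref{prop:amp}. Write each power $|x|^{-s}$ as a positive superposition of Gaussians and truncate the range of variances. The truncated kernels are Schwartz functions, dominated by the original kernels in both position and momentum space. By dominated convergence, the two integrals are Fourier transforms of each other.

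\emph{Inversion.} Write $x'=x/|x|^2$ and $\gamma(x)=\slashed x/|x|$. Then
\[
H_s(x'-y')=|x|^s|y|^sH_s(x-y)\;,\qquad
\slashed H_s(x'-y')=-|x|^s|y|^s\,\gamma(x)\slashed H_s(x-y)\gamma(y)\;.
\]
At an integrated corner, the powers cancel the Jacobian $|x|^{-6}$, and $\gamma(x)^2=1$. The signs cancel because each fermion line contains an even number of kernels. This proves the second claim.

It also shows that the kernel $F$ of a graph in $\CG_\Gamma$ transforms like $T$ under inversions and similarities, and likewise for their absolute versions. These transformations act transitively on triples of distinct points. In particular, $F$ converges at every such triple. At a collinear triple, $FT^{-1}$ is an even element fixed by the stabiliser of a vector, and hence a scalar. By transitivity, it equals the same scalar everywhere. Thus $A_G$ is a multiple of $\Gamma_{\eta,\kappa}$, which proves the first claim.
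\end{proof}

\begin{proposition}\label{prop:star}
For $|\alpha|<\alpha_0$, the solution at $\bc_\star$ has $\zeta(t)=t^{-\eta}$ and is of the form considered in Lemma~\ref{lem:conformal}. The exponents $\eta$ and $\Delta$ are holomorphic in $\alpha$ and satisfy \eqref{eq:exponents}.
\end{proposition}

\begin{proof}
For $(\eta,\kappa,h)$ in a small closed polydisc, let $X$ be the constant sequence
\[
(u_j,v_j,h_j)=(t^{-\eta}-1,\,\kappa\Theta,\,h)\;.
\]
Then $\zeta=t^{-\eta}$ and $\Gamma=\Gamma_{\eta,\kappa}$. By homogeneity, $b$ is a multiple of $w^2$, so $S$ and $D$ are as in Lemma~\ref{lem:conformal}. Moreover, $\Phi_{\bc_\star}(X)$ is a constant sequence $(\tilde u,\tilde v,\tilde h)$ in which $\tilde h$ is a constant function.

Homogeneity also gives $\tilde u(st)=\tilde u(s)+s^{-\eta}\tilde u(t)$, where $\tilde u$ is extended to $(0,\infty)$ by its defining formula. Hence $\tilde u$ is a multiple of $(t^{-\eta}-1)/\eta$, read as $-\log t$ when $\eta=0$. By Lemma~\ref{lem:conformal}, $\tilde v$ is a multiple of $\Theta$. The equation $\Phi_{\bc_\star}(X)=X$ thus reduces to
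\[
\eta=-\log_2(1+\tilde u(2))\;,\qquad\kappa=-\log_2(1+\tilde v(2P_\star))\;,\qquad h=\tilde h\;.
\]
The right-hand sides are continuous and of size $O(\alpha)$, so Brouwer's theorem gives a solution. By uniqueness it is $X^{\bc_\star}$. In particular, $\eta$ and $\kappa$ are holomorphic.

It remains to compute the first order. A skeleton of type $\Gamma$ with $\ell=1$ would have three vertices and no loop. Its boson line would join the two outer vertices and cross the boson leg, which planarity forbids. Hence $\kappa=O(\alpha^2)$.

The only skeleton of type $\Sigma$ with $\ell=1$ has one boson line and no loop. At $X=0$ we have $S=(i\slashed p)^{-1}$ and $D=16/|p|$, and $\zeta_G(t)$ has integrand
\[
\frac1{(2\pi)^3}\,\frac{|q|^2-2q_1^2}{|q|^4}\,\frac{16}{|y|}\;,\qquad q=te_1-y\;.
\]
The mean of $1-2q_1^2/|q|^2$ over a sphere is $\frac13$. The integral over $|y|\le L$ is therefore $\frac8{3\pi^2}\log(L/t)+\mathrm{const}+o(1)$ as $L\to\infty$. This gives \eqref{eq:exponents}.
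\end{proof}

\subsection{Convergence at Large Scales}

Continuity in $\bc$ already shows that the solution at $\bc_\circ$ converges to that at $\bc_\star$ after normalisation. To show that the normalisation is a pure power, we need a summable rate.

\begin{lemma}\label{lem:rate}
For the solution at $\bc_\circ$, the sequences $2^{\eta j}\zeta_j$ and $2^{\kappa j}g_j$ converge to non-zero limits as $j\to-\infty$.
\end{lemma}

\begin{proof}
Write $X=X^{\bc_\circ}$, $X^\star=X^{\bc_\star}$ and $d_J=\sup_{j\le J}\|X_j-X_j^\star\|$. Let $R\ge1$ and $J+R\le0$. Let $Y$ agree with $X$ for $j\le J+R$ and with $X^\star$ for $j>J+R$. Since $\Phi_{\bc_\star}$ is a contraction,
\[
\|\Phi_{\bc_\star}(Y)-X^\star\|\le\tfrac12d_{J+R}\;.
\]

We next compare $\Phi_{\bc_\star}(Y)$ with $\Phi_{\bc_\circ}(X)=X$, normalising both sets of functions at the scale $2^J$. They have the same $S$ and $\Gamma$ at momenta up to $2^{J+R}$. On the range $t\le2^{J+R/2}$, the tail bound of Proposition~\ref{prop:amp} shows that their bubbles differ by $O_\theta(2^{-cR}|w|^2)$. On the same range $|q_+|\le C2^{-cR}$. Hence the differences of the two versions of $D$ and $\nabla D$ obey the bounds of Definition~\ref{def:controlled} there, with an additional factor $2^{-cR}$.

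Now take any three-leg skeleton, with $|P|\le2^{J+1}$. In the region $\bar\mu\le2^{J+R/2-1}$, we exchange the boson lines one at a time and use \eqref{eq:diff}. In the complementary region we use the tail bound. Both gain a factor $2^{-cR}$. Summing over graphs yields
\[
d_J\le\tfrac12d_{J+R}+C2^{-cR}\;.
\]
Iterating this $R$ times with $R=\lfloor\sqrt{|J|}\rfloor$ gives $d_J\le C2^{-c\sqrt{|J|}}$, which is summable. Since $\zeta_{j+1}/\zeta_j=2^{-\eta}+O(d_j)$ and $g_{j+1}/g_j=2^{-\kappa}+O(d_j)$, the claim follows.
\end{proof}

\section{Positivity}\label{sec:pos}

In this section we fix $\bc$ and $\alpha\in(0,\alpha_0)$. Let $\tau$ be the linear functional with moments $W_n^\bc$ on the free $*$-algebra generated by the Schwartz functions. Rotating the disc shows that $\tau$ is tracial. We show that it is positive by comparing it with the scalar product of the full Fock space
\[
\CF=\bigoplus_{n\ge0}\mfH^{\otimes n}\;,\qquad\mfH=L^2\big(\R^3,(2\pi)^{-3}D(p)\,dp\big)\;.
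\]
The direct sum is algebraic, and the tensor products are those of Hilbert spaces.

A graph that turns one particle into several need not define a bounded operator, because gluing it to its mirror image creates a divergent self-energy. We first remove such pieces by a change of variables.

\subsection{Cores}

Consider a skeleton whose legs are divided into a left group and a right group. A \emph{bridge} is a line whose removal disconnects its component; it is necessarily a boson line. In a component with legs on both sides, a bridge is \emph{left-pure} if one of its sides contains only left legs, and \emph{right-pure} if one of its sides contains only right legs. The legs themselves are pure bridges.

\begin{definition}
A \emph{core} is a connected skeleton with $m\ge2$ left legs and $n\ge2$ right legs that has no pure bridge other than its legs.
\end{definition}

The amputated amplitude of a core $G$, together with the delta function expressing momentum conservation, is the kernel of an operator $B_G$ from $\mfH^{\otimes n}$ to $\mfH^{\otimes m}$. Let $B_{m,n}=\sum_G\alpha^{\ell(G)}B_G$.

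\begin{lemma}\label{lem:core}
One has $B_{m,n}^*=B_{n,m}$ and $\|B_{m,n}\|\le(C\alpha^{1/6})^{m+n}$.
\end{lemma}

\begin{proof}
Form a chain of $2r$ copies of a core $G$, every second one reflected, with neighbouring copies joined along all their facing legs. We claim that this chain is a skeleton. A set of vertices within one copy satisfies the required bound, so let $U$ meet several copies.

In the leftmost copy that meets $U$, count the internal lines that leave $U$ and the left legs attached to $U$. If there is no such internal line, then $U$ contains the whole copy, which has at least two left legs. If there is exactly one such line and no such leg, then that line is a pure bridge, which is excluded. The count is therefore at least two. The same holds for the rightmost copy, so $\partial U\ge4$.

Let $|B|$ be the operator obtained by taking the absolute value of the integrand of $B_G$. For $f\ge0$ bounded and compactly supported, set $\beta_r=\langle f,(|B|^*|B|)^rf\rangle$. The third part of Proposition~\ref{prop:amp}, applied to the chain, gives $\beta_r\le C_fC^{2rV}$. The Cauchy--Schwarz inequality gives $\beta_r^2\le\beta_0\beta_{2r}$, and hence
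\begin{equation}\label{eq:power}
\beta_1\le\beta_0^{1-1/r}\beta_r^{1/r}\qquad\text{for }r\in2^{\mathbb N}\;.
\end{equation}
Letting $r\to\infty$ shows that $\|B_G\|\le C^V$. Since $V\ge m+n$, the bound follows from \eqref{eq:ell}. The formula for the adjoint follows from \eqref{eq:mirror}.
\end{proof}

Write $\one_n$ for the identity of $\mfH^{\otimes n}$, and define a Hermitian form on $\CF$ by
\[
\mathsf G=\sum_{r\ge0}\Big(\one_1+\sum_{m,n\ge2}B_{m,n}\Big)^{\otimes r}\;.
\]
Only finitely many terms contribute to each of its matrix elements.

\begin{lemma}\label{lem:factor}
There is a linear map $\mathsf T$ from the free algebra to $\CF$ such that $\tau(x^*y)=\langle\mathsf Tx,\mathsf G\,\mathsf Ty\rangle$.
\end{lemma}

\begin{proof}
For a monomial $y$, consider the skeletons whose right legs are tested against the factors of $y$ and in which each component has at most one left leg. Call the left legs \emph{roots}, and amputate them. Let $\mathsf Ty$ be the sum of the resulting amplitudes with the weights $\alpha^\ell$. The number of roots is at most the degree of $y$.

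Joining skeletons along bridges gives a skeleton. Indeed, a connected set that meets several pieces meets them along a tree, and each of two leaves of this tree contributes at least two outgoing lines. The squared norm of a term of $\mathsf Ty$ is therefore the amplitude of a skeleton. By Proposition~\ref{prop:amp} and \eqref{eq:ell}, the series for $\mathsf Ty$ converges in $\CF$.

Now take a skeleton contributing to $\tau(x^*y)$, and a component with legs on both sides. If some bridge separates all its left legs from all its right legs, then this bridge is unique, since two of them would enclose a set with $\partial U=2$. We cut it. Otherwise, the sides cut off by pure bridges are nested or disjoint, and we cut the maximal pure bridges. There are at least two of each kind, and what remains between them is a core.

This splits the graph uniquely into a reflected graph for $\mathsf Tx$, a graph for $\mathsf Ty$, and an ordered stack of single lines and cores. Conversely, any three such pieces with matching numbers of legs join to a skeleton. The exponent $\ell$ is additive, and reflection conjugates amplitudes by \eqref{eq:mirror}. The identity follows.
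\end{proof}

\subsection{Construction of the Operators}

\begin{proposition}\label{prop:pos}
For every $\bc$ and $\alpha\in(0,\alpha_0)$, the $W_n^\bc$ are the moments of a master field.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:core}, we may assume that
\[
\sum_{m,n\ge2}2^{(m+n-2)/2}\|B_{m,n}\|\le\tfrac12\;.
\]
Let $Q_m(f)=\langle f,(\mathsf G\otimes\one_m)f\rangle$, where the components of $f$ with fewer than $m$ particles are discarded. Separating the last factor in the definition of $\mathsf G$ gives
\begin{equation}\label{eq:rec}
Q_0(f)=|f_0|^2+Q_1(f)+\sum_{m,n\ge2}\langle f,(\mathsf G\otimes B_{m,n})f\rangle\;,
\end{equation}
where $f_0$ is the vacuum component.

We show by induction on $d$ that $Q_0\ge\frac12Q_1\ge0$ on vectors with at most $d$ particles. This is clear for $d=0$. Assume it for $d-1$, and let $f$ have at most $d$ particles. Tensoring the hypothesis with $\one_m$ gives $Q_m(f)\ge\frac12Q_{m+1}(f)\ge0$ for all $m\ge1$. Since $\mathsf G$ is positive on vectors with at most $d-2$ particles, the Cauchy--Schwarz inequality gives
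\[
|\langle f,(\mathsf G\otimes B_{m,n})f\rangle|\le\|B_{m,n}\|\,Q_m(f)^{1/2}Q_n(f)^{1/2}\le2^{(m+n-2)/2}\|B_{m,n}\|\,Q_1(f)\;.
\]
Inserting this into \eqref{eq:rec} completes the induction. By Lemma~\ref{lem:factor}, $\tau$ is positive.

Now perform the GNS construction. For real $f$ and any $x$ in the free algebra, set $\beta_r=\tau(x^*\varphi(f)^{2r}x)$. By \eqref{eq:Wbound}, $\beta_r\le C_x(C\|f\|)^{2r}$. Inequality \eqref{eq:power} holds for this sequence too, and shows that $\varphi(f)$ acts as a bounded self-adjoint operator of norm at most $C\|f\|$. The cyclic vector is tracial, so it defines a faithful normal trace on the von Neumann algebra generated by these operators.
\end{proof}

Taking $\bc=\bc_\circ$ completes the proof of Theorem~\ref{thm:critical}.

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
The exponents are those of Proposition~\ref{prop:star}. Let $\lambda\to0$ in $2^\Z$, so that $\bc_\circ/\lambda\to\bc_\star$. By Lemma~\ref{lem:rate}, $\zeta(\lambda)\sim c_1\lambda^{-\eta}$ and $w(\lambda)\sim c_2\lambda^{1-\Delta}$, with $c_1,c_2>0$. The first part follows from \eqref{eq:scaling} and the locally uniform convergence in Proposition~\ref{prop:fp}.

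In the same way, the moments of $\lambda^{-\Delta}\varphi(f^\lambda)$ converge along $2^\Z$ to $c_2^{-n}W_n^{\bc_\star}$. By \eqref{eq:Wbound}, the convergence is uniform over the compact families $\{f_i^s:1\le s\le2\}$. The limit is homogeneous, so the convergence holds along all $\lambda\to0$. By Proposition~\ref{prop:pos}, these limits are the moments of a master field $\varphi_\star$.

Every M\"obius transformation is a similarity, or a composition of two similarities and one inversion. The third part therefore follows from Proposition~\ref{prop:star} and Lemma~\ref{lem:conformal}.

The components of a planar graph induce a non-crossing partition of its legs, so the free cumulants are the sums over connected graphs. The only connected skeleton with four legs and $\ell=1$ is a single fermion loop. Up to the factor $c_2^{-4}$, the fourth cumulant is thus $\alpha A+O(\alpha^2)$, where $A$ is the amplitude of this loop at $X=0$. If its boundary faces carry $y_1,\dots,y_4$, its amputated kernel is
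\[
-\int\tr\prod_{j=1}^4\big(\slashed y-\slashed y_j\big)^{-1}\frac{dy}{(2\pi)^3}\;.
\]
This function is continuous at points with $y_1=y_2\neq y_3=y_4$. There it equals $-(2\pi)^{-3}\int|y-y_1|^{-2}|y-y_3|^{-2}dy$, which is not zero. Hence $A\neq0$ for some fixed test functions, and the cumulant is non-zero for all sufficiently small $\alpha>0$.
\end{proof}

\end{document}
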